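# Nonlinear transverse instability of generalized solitary and periodic water waves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haragus and Wahlén proved that the generalized solitary waves of a fifth-order KP model are transversely spectrally unstable. They predicted the same for true water waves, and they left nonlinear instability open even for the model. We prove nonlinear transverse instability for the full three-dimensional water-wave problem: smooth, compactly supported perturbations, arbitrarily small in every Sobolev norm, grow to a fixed pointwise size. This follows from a general theorem, valid at any amplitude, that spectral instability of a periodic tail implies nonlinear instability. The theorem also applies to Stokes waves in finite depth. Finally, we settle the question for the model.

## 1. Introduction

### 1.1 Setting

An irrotational fluid occupies $\{-1<z<\eta(t,X)\}$, where $X=(x,y)\in\mathbb R^2$. Let $\psi$ be the surface potential and $G=G(\eta)$ the Dirichlet–Neumann operator. In a frame moving with speed $c$, the vertical and horizontal surface velocities are
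$$B=\frac{G\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta-(c,0).$$
With gravity $g>0$, surface tension $\beta\ge0$ and Bernoulli constant $b$, the Euler equations for $U=(\eta,\psi)$ are
$$\partial_tU=\mathcal F(U):=\begin{pmatrix}c\eta_x+G\psi\\ c\psi_x+b-g\eta-\frac12|\nabla\psi|^2+\frac12(1+|\nabla\eta|^2)B^2+\beta\,\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}\end{pmatrix}.\tag{1}$$

Let $\mathcal C^k=C_b^{k,1/2}$ be the Hölder space, with norm $|\cdot|_k$, and let $\mathcal C^\infty=\bigcap_k\mathcal C^k$. We always require $\inf\eta>-1$.

A *line wave* is a $y$-independent $U_*\in\mathcal C^\infty$ with $\mathcal F(U_*)=0$. When $\beta=0$ we also require the usual Taylor and non-stagnation conditions, $\inf(g+V\cdot\nabla B)>0$ and $\inf|V|>0$.

A periodic line wave $U_p$ is a *tail* of $U_*$ if $U_*(\cdot+x_n)\to U_p$ locally uniformly for some sequence $x_n$. A periodic wave is its own tail. A generalized solitary wave converges to nonflat periodic tails as $x\to\pm\infty$.

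We call $U_p$ *spectrally unstable* if
$$D\mathcal F(U_p)\big(e^{i\xi\cdot X}v\big)=\lambda e^{i\xi\cdot X}v,\qquad \sigma:=\operatorname{Re}\lambda>0,\tag{2}$$
for some $\xi=(\xi_1,\ell)\in\mathbb R^2$ and some smooth $v(x)\not\equiv0$ with the period of $U_p$.

### 1.2 Previous results

- Generalized solitary water waves exist for Bond number $0<\beta/g<1/3$ and Froude number $c/\sqrt g$ slightly above 1 (Beale, Sun, Iooss–Kirchgässner [IK], Lombardi [Lo]).
- Haragus–Wahlén [HW] proved their transverse spectral instability in the fifth-order KP model.
- Haragus–Truong–Wahlén [HTW] proved transverse *linear* instability of small periodic gravity–capillary waves for (1). Their amplitude threshold depends on parameters fixed away from Froude number 1, the value at which generalized solitary waves bifurcate.
- Rousset–Tzvetkov [RT] proved nonlinear transverse instability of *decaying* solitary waves with strong surface tension. There the instability comes from isolated eigenvalues at each transverse frequency.
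- Small Stokes waves ($\beta=0$) in finite depth are *spectrally* unstable. See [BM] for the Benjamin–Feir instability and [CNS, JRSY] for transverse instability.
- Chen–Su [CS] proved nonlinear modulational instability of small two-dimensional deep-water Stokes waves under long periodic perturbations. Jin–Liao–Lin [JLL] treated localized perturbations, in $L^2$, for one-dimensional model equations.

I know of no earlier nonlinear instability theorem for generalized solitary water waves, or for periodic solutions of (1) under localized perturbations. The literature is cited from memory.

### 1.3 New results

**Theorem 1.** *Let $\beta\ge0$, and let $U_*$ be a line wave, of any amplitude, with a spectrally unstable tail. There is $\kappa>0$ such that, for all small $\varepsilon>0$, there are $W_0^\varepsilon\in C_c^\infty(\mathbb R^2)$ and $0<T_\varepsilon\le2\sigma^{-1}\log(1/\varepsilon)$ with the following properties.*

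1. *$\|W_0^\varepsilon\|_{H^s}\le C_s\varepsilon$ for every $s$.*
2. *Equation (1) has a unique solution $U\in C^1([0,T_\varepsilon];\mathcal C^\infty)$ with $U(0)=U_*+W_0^\varepsilon$. It is bounded in $\mathcal C^2$ uniformly in $\varepsilon$.*
3. *$\|\eta(T_\varepsilon)-f\|_{L^\infty(\mathbb R^2)}\ge\kappa$ for every function $f$ of $x$ alone. If $\ell\neq0$ in (2), then also $\|\partial_y\eta(T_\varepsilon)\|_{L^\infty}\ge\kappa$.*

In particular, the instability is orbital.

Put $G_k=k\tanh k$ and $\omega(k)=\sqrt{(g+\beta k^2)G_k}$.

**Theorem 2.** *Fix positive reference values of $(g,\beta,c,k)$ satisfying*
$$\omega(k)=ck,\qquad \omega(k/2)<ck/2.\tag{3}$$
*The inequality follows from the equality whenever $c^2\ge g$. There is $\delta>0$ such that, for all parameters within $\delta$ of the reference values, every $2\pi/k$-periodic line wave with zero mean and $0<|U_p|_2<\delta$ is spectrally unstable, with $\ell\ne0$ and $\sigma\ge\delta\|\eta_p\|_{L^\infty}$.*

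This statement is uniform across Froude number 1, which gives the main application.

**Corollary 3.** *For every Bond number in $(0,1/3)$, the small-amplitude generalized solitary water waves of [IK, Lo] are nonlinearly transversely unstable. All conclusions of Theorem 1 hold, with $\ell\neq0$, however small the nonzero ripples are.*

**Corollary 4.** *In every finite depth, Stokes waves of sufficiently small amplitude are nonlinearly unstable in the sense of Theorem 1.*

Section 7 answers the nonlinear question of [HW] for the model equation. Note that $\kappa$ depends on the wave and that the perturbation is placed in the tail. We do not claim that the core of the wave is destroyed.

### 1.4 Method and credit

We construct a growing wave packet to arbitrary order. Expanding from $t=-\infty$ removes the need for a most unstable mode or for sharp semigroup bounds. When the packet reaches a fixed height, its $L^2$ norm is of order $1/\varepsilon$, so Sobolev energy estimates cannot control the error. We therefore solve (1) in spaces of bounded functions. Our linear estimates there lose derivatives, which we recover by a Nash–Moser iteration that is uniform in the length of the time interval.

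High-order approximate solutions are Grenier's idea [Gr], used for water waves in [RT]. Exponential expansions from infinite time appear in work of Duyckaerts–Merle and Côte–Le Coz. The good unknown and the use of Nash–Moser for water waves follow Lannes [La]. The iteration is Moser's, in the style of [SR], with Zehnder's idea of an approximate inverse. The mechanism in Theorem 2 is the three-wave resonance of McGoldrick and Hasselmann.

## 2. Preliminaries

Call a map *uniformly smooth* if it and all its derivatives are bounded on bounded sets on which $\inf\eta$ stays away from $-1$. For an operator $T$, write $T^\xi=e^{-i\xi\cdot X}Te^{i\xi\cdot X}$.

### 2.1 Elliptic facts

The map $(X,z)\mapsto(X,z+(1+z)\eta)$ transforms Laplace's equation into a problem on the strip $\mathbb R^2\times(-1,0)$:
$$\nabla_{X,z}\cdot Q\nabla_{X,z}\Phi=0,\qquad\Phi|_{z=0}=\psi,\qquad\partial_z\Phi|_{z=-1}=0.\tag{4}$$
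Here $Q$ is symmetric, positive definite and a smooth function of $(z,\eta,\nabla\eta)$, and $G\psi=e_3\cdot Q\nabla_{X,z}\Phi|_{z=0}$. We use four standard facts.

**(E1) Hölder theory.** For $k\ge2$ and $\eta\in\mathcal C^k$, the inhomogeneous version of (4) defines an isomorphism $\mathcal C^k\to\mathcal C^{k-2}\times\mathcal C^k\times\mathcal C^{k-1}$. This follows from Schauder estimates and the maximum principle for bounded functions in a layer, with barrier $\mathrm{const}-(z+2)^2$ in physical coordinates. Hence $\mathcal F:\mathcal C^k\to\mathcal C^{k-1}\times\mathcal C^{k-2}$ and $B,V:\mathcal C^k\to\mathcal C^{k-1}$ are uniformly smooth.

**(E2) Sobolev theory.** For $-\frac12\le s\le\frac32$, the map $(\eta,\xi)\mapsto G(\eta)^\xi$ is uniformly smooth from $\mathcal C^{10}\times\mathbb R^2$ to $\mathcal B(H^{s+1},H^s)$. The operator $G+1$ is symmetric, coercive on $H^{1/2}$, and an isomorphism $H^{s+1}\to H^s$, with uniform bounds. This follows from Lax–Milgram, $H^3$ regularity for the Dirichlet and Robin problems, and interpolation.

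The same holds for $G^\xi$ on a period cell, and there for all $s\ge-\frac12$ if $\eta$ is smooth. By uniqueness, the Hölder and Sobolev definitions of $G$ agree on $H^\infty$.

**(E3) Locality.** Suppose $U_n$ is bounded in every $\mathcal C^k$, has depth bounded below, and converges locally uniformly to $U$. Then $G(\eta_n)\psi_n\to G(\eta)\psi$ and $\mathcal F(U_n)\to\mathcal F(U)$ locally uniformly, with all derivatives. This follows from Arzelà–Ascoli and uniqueness in (E1).

**(E4) Tame estimates.** Suppose $\Psi:\mathcal C^p\to\mathcal C^0$ is uniformly smooth and commutes with translations. Then, for smooth arguments,
$$|D^j\Psi(U)[h_1,\dots,h_j]|_k\le C\Big(\sum_i|h_i|_{p+k}\prod_{l\ne i}|h_l|_p+(1+|U|_{p+k})\prod_l|h_l|_p\Big),$$
where $C$ depends on $U$ only through $|U|_p$ and the minimal depth. To see this, write spatial derivatives as derivatives along translations, apply the chain rule, and interpolate.

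### 2.2 Linearization

Define
$$\mathcal T(\zeta,\phi)=(\zeta,\phi+B\zeta),\qquad P\zeta=-\beta\nabla\cdot\Big(\frac{\nabla\zeta}{(1+|\nabla\eta|^2)^{1/2}}-\frac{(\nabla\eta\cdot\nabla\zeta)\nabla\eta}{(1+|\nabla\eta|^2)^{3/2}}\Big).$$
Under the variation $\mathcal T(\zeta,\phi)$ of $U$, the Eulerian variation of the potential is the bounded harmonic extension of $\phi$. This gives the usual formula [La]:
$$D\mathcal F(U)\,\mathcal T\binom\zeta\phi=\mathcal T\binom{G\phi-\nabla\cdot(V\zeta)}{-V\cdot\nabla\phi-(P+g+V\cdot\nabla B)\zeta}.\tag{5}$$
Set $\mathcal R(U)=\partial_tU-\mathcal F(U)$, $\ \mathfrak a(U)=g+V\cdot\nabla B+DB(U)[\mathcal F(U)]$, and
$$A(U)\binom\zeta\phi=\binom{G\phi-\nabla\cdot(V\zeta)}{-V\cdot\nabla\phi-(P+\mathfrak a)\zeta}.$$
For time-dependent $U$ and $u=(\zeta,\phi)$, formula (5) gives
$$(\partial_t-D\mathcal F(U))\mathcal Tu=\mathcal T(\partial_t-A(U))u+\big(0,\ \zeta\,DB(U)[\mathcal R(U)]\big).\tag{6}$$

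We use the following spaces $Y^s$, order $m$ and coefficient $\mathfrak a_0$.

| | $Y^s$ | $m$ | $\mathfrak a_0$ |
|---|---|---|---|
| $\beta>0$ | $H^{s+1}\times H^{s+1/2}$ | $3/2$ | $1$ |
| $\beta=0$ | $H^s\times H^{s+1/2}$ | $1$ | $\mathfrak a$ |

Let $E$ be the Hermitian form with
$$E(u,u)=\langle(P+\mathfrak a_0)\zeta,\zeta\rangle+\langle G\phi,\phi\rangle+\|\phi\|_{H^{-1}}^2.$$
By (E1) and (E2), the operator $A(U)^\xi\in\mathcal B(Y^m,Y^0)$ and the form $E$ on $Y^0$ are uniformly smooth in $(U,\xi)\in\mathcal C^{10}\times\mathbb R^2$.

**Lemma 5.** *Let $U$ range over a bounded subset of $\mathcal C^{10}$ with depth bounded below. If $\beta=0$, assume also $\mathfrak a\ge\mathrm{const}>0$. Then, uniformly,*
$$E(u,u)\simeq\|u\|_{Y^0}^2,\qquad|\operatorname{Re}E(Au,u)|\le C\|u\|_{Y^0}^2.\tag{7}$$
*If $\beta>0$ and $\mu$ is large, then $\mu-A:Y^{3/2}\to Y^0$ is invertible and*
$$\mu\|u\|_{Y^0}+\|u\|_{Y^{3/2}}\le C\|(\mu-A)u\|_{Y^0}.\tag{8}$$

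*Proof.* The norm equivalence follows from (E2) and interpolation.

In $\operatorname{Re}E(Au,u)$, the coupling terms cancel except for $\operatorname{Re}\langle(\mathfrak a_0-\mathfrak a)\zeta,G\phi\rangle$. This term and the $H^{-1}$ pairing are $O(\|u\|_{Y^0}^2)$. So is $\operatorname{Re}\langle(P+\mathfrak a_0)\zeta,\nabla\cdot(V\zeta)\rangle$, by integration by parts. Finally, if $\Phi$ solves (4) with data $\phi$, then
$$\operatorname{Re}\langle G\phi,V\cdot\nabla\phi\rangle=\operatorname{Re}\int Q\nabla_{X,z}\Phi\cdot\nabla_{X,z}(V\cdot\nabla_X\bar\Phi)=O(\|\nabla_{X,z}\Phi\|_{L^2}^2),$$
by integration by parts in $X$. This proves (7).

Let $\beta>0$. The operator $A$ differs from the isomorphism
$$u\mapsto\big((G+1)\phi,\,-(P+1)\zeta\big),\qquad Y^{3/2}\to Y^0,\tag{9}$$
by an operator bounded from $Y^1$ to $Y^0$. Interpolation gives $\|u\|_{Y^{3/2}}\le C(\|Au\|_{Y^0}+\|u\|_{Y^0})$. Together with (7), this yields (8). Surjectivity holds at $U=0$ by Fourier transform. It follows in general by the continuity method along $\tau U$, $0\le\tau\le1$. ∎

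**Lemma 6.** *Let $U_p$ be a periodic line wave, $\xi\in\mathbb R^2$, $\mu\in\mathbb C$, $p\in\mathbb N_0$, and let $q(x)$ be smooth with the same period. There is a polynomial $\tilde q(t,x)$ in $t$, with smooth periodic coefficients, such that*
$$\big(\partial_t-D\mathcal F(U_p)^\xi\big)(e^{\mu t}\tilde q)=t^pe^{\mu t}q.$$

*Proof.* On the period cell, $\nu-A(U_p)^\xi:Y^{s+m}\to Y^s$ is Fredholm of index zero for all $\nu\in\mathbb C$ and $s\ge0$. Indeed, up to sign it is a compact perturbation of the conjugate of (9) if $\beta>0$. If $\beta=0$, it is a compact perturbation of $V_1\partial_x$, and $V_1$ does not vanish.

The computation proving (7) also applies on the cell and gives injectivity for large real $\nu$. By the analytic Fredholm theorem, the inverse is meromorphic in $\nu$. By elliptic regularity, its poles do not depend on $s$. Since $D\mathcal F(U_p)=\mathcal TA\mathcal T^{-1}$, we may take
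$$e^{\mu t}\tilde q=\operatorname*{Res}_{\nu=\mu}\ \frac{p!\,e^{\nu t}}{(\nu-\mu)^{p+1}}\,\mathcal T(\nu-A^\xi)^{-1}\mathcal T^{-1}q.\qquad∎$$

## 3. The linear problem for bounded data

Fix a line wave $U_*$. For $I=[t_-,t_+]$ and $U\in C^1(I;\mathcal C^\infty)$, put
$$N_k(U)=\sup_I\big(|U-U_*|_k+|\partial_tU|_k\big).$$
Fix $\delta_0\in(0,1)$ so that Lemma 5 applies on $\{|U-U_*|_{10}\le\delta_0\}$.

**Proposition 7.** *Suppose $N_{11}(U)\le\delta_0$ and $f\in C(I;\mathcal C^\infty)$. The problem $\partial_tu=A(U)u+f$, $u(t_-)=0$, has a unique solution in $C^1(I;\mathcal C^\infty)$, and*
$$|u(t)|_k\le C_k\int_{t_-}^te^{C_k(t-\tau)}\big(|f(\tau)|_{k+21}+N_{k+21}(U)\,|f(\tau)|_1\big)\,d\tau.\tag{10}$$
*The constants $C_k$ do not depend on $I$, $U$ or $f$.*

*Proof.* **Step 1: rescaled norms.** Choose $J\in3\mathbb N$ with $k+8\le J\le k+10$. With $\theta_0$ a large constant, set
$$\theta=\theta_0(1+N_{J+11})^{1/J},\qquad[u]_s=\|(\theta^2-\Delta)^{s/2}u\|_{Y^0}.$$
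Constants below depend on $J$ but not on $\theta$. For integer $s$, we have $[u]_s\simeq\sum_{|\alpha|\le s}\theta^{s-|\alpha|}\|\partial^\alpha u\|_{Y^0}$. Interpolation gives
$$|U|_{10+j}+|\partial_tU|_{10+j}\le C\theta^{j-1},\qquad1\le j\le J.$$

Let $\operatorname{ad}^\alpha$ denote iterated commutators with spatial derivatives. Translation invariance gives $\operatorname{ad}^\alpha A(U)=\partial_h^\alpha A(U(\cdot+h))|_{h=0}$. By the chain rule,
$$\|\operatorname{ad}^\alpha Z\|_{Y^m\to Y^0}\le C\theta^{|\alpha|-1},\qquad1\le|\alpha|\le J,\tag{11}$$
where $Z$ is $A$, $\partial_tA$, or $\partial_{\xi_i}^lA^\xi|_{\xi=0}$ with $l\le3$. The Leibniz rule for integer $s$, followed by interpolation, gives
$$[Zu]_s\le C[u]_{s+m},\qquad0\le s\le J.\tag{12}$$

**Step 2: Sobolev estimates.** We show that $A(U(t))$ has a propagator $\mathcal S$ on every $Y^s$, with
$$[\mathcal S(t,\tau)u]_s\le Ce^{C(t-\tau)}[u]_s,\qquad0\le s\le J,\quad t\ge\tau.\tag{13}$$
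For $s=0$ the bound follows from (7) and the boundedness of $\partial_tE$. By interpolation, only existence and the case $s=J$ remain.

*Case $\beta>0$.* Put $\mu=\theta^{3/2}$ and $R=(\mu-A)^{-1}$. By (8), $[Rf]_{3/2}\le C[f]_0$. The commutator $\operatorname{ad}^\alpha R$ is a sum of products $R(\operatorname{ad}^{\alpha_1}A)R\cdots(\operatorname{ad}^{\alpha_l}A)R$ with $\sum\alpha_i=\alpha$. Hence $[(\operatorname{ad}^\alpha R)f]_{3/2}\le C\theta^{|\alpha|}[f]_0$. As in (12), we obtain $[Rf]_{s+3/2}\le C[f]_s$ for $0\le s\le J$.

Therefore $S(t)=(\mu-A)^{2J/3}$ is a $C^1$ family of isomorphisms $Y^J\to Y^0$ commuting with $A$, and
$$[Su]_0\simeq[u]_J,\qquad[(\partial_tS)u]_0\le C[u]_J.$$

Kato's theorem [K, Proposition 3.4 and Theorem 6.1] gives a unique propagator, strongly continuous on $Y^0$ and $Y^J$, under the following hypotheses:

- the operators $A(t)$ generate uniformly quasi-contractive semigroups for equivalent norms that are Lipschitz in $t$;
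- $A\in C(I;\mathcal B(Y^J,Y^0))$;
- there is a $C^1$ family of isomorphisms $S(t):Y^J\to Y^0$ with $SAS^{-1}=A$.

The first holds by Lemma 5 and Lumer–Phillips, and we have checked the others. Since $J$ can be arbitrarily large, the propagator preserves every $Y^s$. A homogeneous solution satisfies $\partial_t(Su)=A(Su)+(\partial_tS)u$. Thus $\frac d{dt}E(Su,Su)\le CE(Su,Su)$, which gives (13).

*Case $\beta=0$.* Apply (7) to $\theta^{J-|\alpha|}\partial^\alpha u$ for $|\alpha|\le J$. Since $m=1$, (11) bounds all commutator terms by $C[u]_J$. This gives (13) as an a priori estimate.

For existence, add a viscosity term $\nu\Delta u$ and solve using the heat semigroup. Translation invariance of $E$ gives
$$\operatorname{Re}E(\Delta u,u)\le-C^{-1}\|\nabla u\|_{Y^0}^2+C\|u\|_{Y^0}\|\nabla u\|_{Y^0}\le C'\|u\|_{Y^0}^2.$$
The estimates are therefore uniform in $\nu\le1$, and we can let $\nu\to0$.

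**Step 3: spatial decay.** Take a partition of unity $\sum_{n\in\mathbb Z^2}\chi_0(X-n)=1$ with $\chi_0\in C_c^\infty$. Let $f_n=\chi_0(\cdot-n)f$, and let $u_n$ be the Sobolev solution with source $f_n$ and zero initial data.

The function $e^{-i\xi\cdot(X-n)}u_n$ solves the equation with operator $A^\xi$ and source $e^{-i\xi\cdot(X-n)}f_n$. Both are smooth in $\xi$, and the propagator of $A^\xi$ is conjugate to $\mathcal S$. Duhamel's formula for difference quotients shows that this solution is smooth in $\xi$, with values in every $Y^s$.

Differentiate at $\xi=0$. The functions $u_{n,j}=(-i(x-n_1))^ju_n$ satisfy
$$(\partial_t-A)u_{n,j}=(-i(x-n_1))^jf_n+\sum_{l=1}^j\binom jl\big(\partial_{\xi_1}^lA^\xi|_{\xi=0}\big)u_{n,j-l}.$$
By (12), (13) and induction on $j\le3$,
$$[u_{n,j}(t)]_{J-2j}\le C\int_{t_-}^te^{C(t-\tau)}\big(|f|_{J+1}+\theta^J|f|_1\big)d\tau.$$
The same holds with $y-n_2$ in place of $x-n_1$.

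Now $Y^{J-6}\subset\mathcal C^k$, and $\sum_n\langle X-n\rangle^{-3}$ is bounded. Hence $u=\sum_nu_n$ converges locally with all derivatives and satisfies (10). By (E3) it solves the time-integrated equation, so $u\in C^1(I;\mathcal C^\infty)$.

**Step 4: uniqueness.** Let $u$ solve the problem with $f=0$. Let $\chi_L=\chi(\cdot/L)$, where $\chi\in C_c^\infty$ equals 1 near the origin. Then $\chi_Lu$ is the Sobolev solution with source $[\chi_L,A]u$. It therefore coincides with the solution constructed in Step 3.

This source is $O(1/L)$ in every $\mathcal C^k$. For the term $[\chi_L,G]$, apply (E1) to $\chi_L\Phi$; the other terms are local. Now (10) gives $u=0$ as $L\to\infty$. ∎

## 4. From approximate to exact solutions

**Proposition 8.** *There are $k_*,\gamma_0,\delta_1>0$, depending only on $U_*$ and the physical parameters, with the following property. Let $\gamma\ge\gamma_0$ and $I=[t_-,t_+]\subset(-\infty,0]$. Suppose $U^a\in C^1(I;\mathcal C^\infty)$ satisfies*
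$$N_{k_*}(U^a)\le\delta_1,\qquad|\mathcal R(U^a)(t)|_{k_*}\le\delta_1e^{\gamma t}.$$
*Then (1) has a unique solution $U\in C^1(I;\mathcal C^\infty)$ with $U(t_-)=U^a(t_-)$, and $|U(t)-U^a(t)|_2\le e^{\gamma t}$.*

*Proof.* Put
$$\|f\|_j=\sup_Ie^{-\gamma t}|f(t)|_j,\qquad\|w\|_j'=\|w\|_j+\|\partial_tw\|_j.$$
These norms dominate the unweighted ones, because $t\le0$. Set $d=40$, $k=10d(1+6d)$ and $k_*=k+2d$. Let $\gamma_0=1+\max_{j\le k_*}C_j$, with $C_j$ from (10), and require $\delta_1\le\delta_0/2$.

**One step.** Let $U=U^a+w$ with $\|w\|'_{2d}\le\delta_0/2$. Define $v=\mathcal Tu$, where
$$(\partial_t-A(U))u=-\mathcal T^{-1}\mathcal R(U),\qquad u(t_-)=0.\tag{14}$$
By (E4), (10) and the equation for $\partial_tu$, for $0\le j\le k$,
$$\begin{aligned}\|\mathcal R(U)\|_{j+d}&\le C(1+\|w\|'_{j+2d}),\\ \|v\|_j'&\le C\big(\|\mathcal R(U)\|_{j+d}+(1+\|w\|'_{j+d})\|\mathcal R(U)\|_d\big).\end{aligned}\tag{15}$$
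By the choice of $\gamma_0$, the constants do not depend on $I$ or $\gamma$.

For small $h$, (6) and (14) give
$$\mathcal R(U+h)=(\partial_t-D\mathcal F(U))(h-v)+\big(0,v_1DB(U)[\mathcal R(U)]\big)-\big(\mathcal F(U+h)-\mathcal F(U)-D\mathcal F(U)h\big).$$
Reading (14) as a formula for $\mathcal R(U)$ gives $\|\mathcal R(U)\|_{d+1}\le C\|v\|'_{2d}$. Hence
$$\|\mathcal R(U+h)\|_d\le C\big(\|h-v\|'_{2d}+(\|v\|'_{2d})^2+(\|h\|'_{2d})^2\big).\tag{16}$$

**Iteration.** Let $\Pi_\Lambda$ be a smooth spatial Fourier cutoff at frequency $\Lambda$. For $i\le j$,
$$|\Pi_\Lambda v|_j\le C\Lambda^{j-i}|v|_i,\qquad|v-\Pi_\Lambda v|_i\le C\Lambda^{i-j}|v|_j.$$
Put $\Lambda_{n+1}=\Lambda_n^{3/2}$, $w_0=0$, and $w_{n+1}=w_n+h_n$. Here $h_n=\Pi_{\Lambda_n}v_n$, and $v_n$ is given by (14) at $U^a+w_n$.

We claim that, if $\Lambda_0$ is large and $\delta_1\le\Lambda_0^{-1}$, then
$$\|w_n\|'_{2d}\le\delta_0/2,\qquad e_n:=\|\mathcal R(U^a+w_n)\|_d\le\Lambda_n^{-1},\qquad H_n:=1+\|w_n\|'_{k+2d}\le\Lambda_n^{6d}.$$
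This holds for $n=0$. Assume it up to $n$. By (15), $\|v_n\|_0'\le C\Lambda_n^{-1}$ and $\|v_n\|'_k\le CH_n$. Interpolation and the choice of $k$ give
$$\|v_n\|'_{2d}+\|h_n\|'_{2d}\le C\Lambda_n^{-4/5},\qquad\|h_n-v_n\|'_{2d}\le C\Lambda_n^{8d-k}\le C\Lambda_n^{-2}.$$
Summing the first bound gives $\|w_{n+1}\|'_{2d}\le\delta_0/2$. By (16), $e_{n+1}\le C\Lambda_n^{-8/5}\le\Lambda_{n+1}^{-1}$. Finally, $H_{n+1}\le C\Lambda_n^{2d}H_n\le\Lambda_n^{9d}=\Lambda_{n+1}^{6d}$. This proves the claim.

Thus $w_n\to w$ in $\|\cdot\|'_{2d}$, with $w(t_-)=0$. The function $U=U^a+w$ solves (1) and obeys the stated bound.

**Smoothness.** For any $\tilde k>k$, (15) holds at $j=\tilde k$ with a constant depending on $\tilde k$, $I$, $\gamma$ and $U^a$. The corresponding quantities $\tilde H_n$ satisfy $\tilde H_{n+1}\le\tilde C\Lambda_n^{2d}\tilde H_n$, so $\tilde H_n=O(\Lambda_n^{6d})$. Interpolating with $\|v_n\|'_0\le C\Lambda_n^{-1}$ shows that $w_n$ converges in $\|\cdot\|_j'$ whenever $j(1+6d)<\tilde k$. Hence $U\in C^1(I;\mathcal C^\infty)$.

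**Uniqueness.** Let $U+\mathcal Tu$ be another solution with the same data. By (6), $(\partial_t-A(U))u=f$, where $\mathcal Tf$ is the quadratic Taylor remainder. By (E4), $|f|_{23}\le C|u|_2$, with $C$ depending on higher norms of the two solutions. Estimate (10) with $k=2$ and Gronwall's lemma give $u=0$. ∎

## 5. Wave packets and the proof of Theorem 1

Assume (2). Put $\rho(t)=e^{\sigma t/2}$, and define $t_\varepsilon$ by $\rho(t_\varepsilon)=\varepsilon$. Then $\varepsilon\le\rho\le1$ on $[t_\varepsilon,0]$. Fix a real smooth cutoff $\chi$, supported in the unit disc and equal to 1 near 0. Set
$$W_2=\chi(\varepsilon X)\operatorname{Re}\big(e^{\lambda t+i\xi\cdot X}v(x)\big).$$

**Proposition 9.** *For every integer $M\geq3$ there are $t_1\le0$ and real smooth functions $W^\varepsilon(t,X)$, supported in $|X|\le1/\varepsilon$, such that for all $k$ and $t_\varepsilon\le t\le t_1$,*
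$$|W^\varepsilon|_k+|\partial_tW^\varepsilon|_k\le C_k\rho^2,\qquad|W^\varepsilon-W_2|_k\le C_k\rho^{5/2},\qquad|\mathcal R(U_p+W^\varepsilon)|_k\le C_k\rho^M.$$
*Neither $t_1$ nor $C_k$ depends on $\varepsilon$.*

*Proof.* A *packet of degree $j$* is a finite sum of terms
$$\varepsilon^n\,t^pe^{\mu t}\,\alpha(\varepsilon X)\,e^{i\xi'\cdot X}q(x),\qquad n+2\sigma^{-1}\operatorname{Re}\mu=j.\tag{17}$$
Here $n,p\in\mathbb N_0$, $\xi'\in\mathbb R^2$, $\alpha$ is smooth and supported in the unit disc, and $q$ is smooth with the period of $U_p$. None of these data depends on $\varepsilon$. On the strip we allow $q=q(x,z)$. A packet of degree $j$ and its time derivative are $O(\rho^{j-1/2})$ in every $\mathcal C^k$.

Write $f\in\mathcal O_j$ if there are packets $f_i$ of degree $i=j,j+1,\dots$ such that
$$\Big|f-\sum_{i=j}^{N}f_i\Big|_k\le C_{k,N}\,\rho^N\qquad\text{for all }k\text{ and all }N\ge j.$$
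We have $\mathcal O_i\mathcal O_j\subset\mathcal O_{i+j}$. Each class is preserved by spatial derivatives, traces, complex conjugation and multiplication by smooth periodic functions.

It is also preserved by the solution operator of the inhomogeneous problem (4) at $\eta_p$. Indeed, by uniqueness and translation invariance, data of the form $e^{i\xi'\cdot X}q$ have a solution of the same form. Multiplying that solution by $\varepsilon^nt^pe^{\mu t}\alpha(\varepsilon X)$ solves the problem with data (17), up to packets of degrees $j+1$ and $j+2$. Repeat this correction, and bound the final remainder by (E1).

Differentiating (4) with respect to $\eta$ shows that every multilinear map $D^l\mathcal F(U_p)$ is built from finitely many of these operations. Hence it maps $\mathcal O_{j_1}\times\dots\times\mathcal O_{j_l}$ to $\mathcal O_{j_1+\dots+j_l}$. Moreover, modulo $\mathcal O_{j+1}$, the operator $D\mathcal F(U_p)$ acts on (17) by replacing $q$ with $D\mathcal F(U_p)^{\xi'}q$.

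Taylor's formula, (E1) and (2) now give $\mathcal R(U_p+W_2)\in\mathcal O_3$. Here and below we restrict to $t\le t_1$, with $t_1$ negative enough that the depth stays bounded below.

Suppose $W=W_2+\dots+W_{j-1}$ is a sum of real packets of the indicated degrees, and $\mathcal R(U_p+W)\in\mathcal O_j$. Its leading packet $R_j$ may be taken real. Apply Lemma 6 to each term of $R_j$ and take the real part. This gives a real packet $W_j$ of degree $j$ with
$$(\partial_t-D\mathcal F(U_p))W_j+R_j\in\mathcal O_{j+1}.$$
The nonlinear terms containing $W_j$ lie in $\mathcal O_{j+2}$. Hence $\mathcal R(U_p+W+W_j)\in\mathcal O_{j+1}$. Take $W^\varepsilon=W_2+\dots+W_M$. ∎

**Proof of Theorem 1.**

*Normalization.* The first component $v_1$ of the eigenfunction is not identically zero. Otherwise (5) gives $G^\xi v_2=0$. The harmonic extension of $e^{i\xi\cdot X}v_2$ then has zero Dirichlet energy on a cell, so it is constant. The second row of (5) gives $\lambda v_2=0$, a contradiction. We may therefore assume $e^{i\xi_1x_0}v_1(x_0)=1$ for some $x_0$.

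*Choice of constants.* Take $\gamma=\max(\gamma_0,2\sigma)$, and take $M$ with $M\sigma/2\ge\gamma+1$. Let $W^\varepsilon$ be given by Proposition 9. Choose $t_+\le t_1$, independent of $\varepsilon$, with $t_+\operatorname{Im}\lambda\in2\pi\mathbb Z$ and so negative that on $I=[t_\varepsilon,t_+]$
$$|W^\varepsilon|_{k_*}+|\partial_tW^\varepsilon|_{k_*}\le\delta_1,\qquad|\mathcal R(U_p+W^\varepsilon)|_{k_*}\le\tfrac12\delta_1e^{\gamma t},\qquad|W^\varepsilon-W_2|_0+e^{\gamma t}\le\tfrac14\rho^2.\tag{18}$$

*Placing the packet in the tail.* Fix a small $\varepsilon$ and put $U_n=U_*(\cdot+x_n)$. We claim that
$$\mathcal F(U_n+W^\varepsilon)-\mathcal F(U_p+W^\varepsilon)\to0\quad\text{in }C(I;\mathcal C^{k_*}).$$
If not, some spatial derivative of this difference stays away from zero along a sequence of points $(\tau_n,X_n)$, and we may assume that $\tau_n$ converges. A bounded subsequence of $X_n$ contradicts (E3). If $|X_n|\to\infty$, translate by $X_n$. The compactly supported $W^\varepsilon$ disappears in the limit, and subsequences of the translates of $U_n$ and $U_p$ converge to zeros of $\mathcal F$. By (E3) both terms tend to zero, again a contradiction.

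For large $n$, the function $U^a=U_*+W^\varepsilon(t,x-x_n,y)$ therefore satisfies the hypotheses of Proposition 8. Let $U$ be the resulting exact solution.

*Conclusion.* The initial perturbation is $O(\varepsilon^2)$ in every $\mathcal C^k$ and is supported in a disc of radius $1/\varepsilon$. It is thus $O(\varepsilon)$ in every $H^s$. Also $T_\varepsilon:=t_+-t_\varepsilon\le2\sigma^{-1}\log(1/\varepsilon)$.

Put $\kappa_0=e^{\sigma t_+}$. By (18),
$$\big|\eta(t_+,x_0+x_n,y)-\eta_*(x_0+x_n)-\kappa_0\chi(\varepsilon x_0,\varepsilon y)\cos(\ell y)\big|\le\kappa_0/4.$$
Comparing $y=0$ with $y=2/\varepsilon$ shows that $\eta(t_+)$ is at distance at least $\kappa_0/4$ from every function of $x$. If $\ell\ne0$, comparing $y=0$ with $y=\pi/\ell$ gives $\|\partial_y\eta(t_+)\|_{L^\infty}\ge3|\ell|\kappa_0/(2\pi)$. A shift of time completes the proof. ∎

## 6. Instability of the ripples

**Proof of Theorem 2.** All constants below are uniform for parameters near the reference values.

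**Step 1: the dispersion relation.** The function
$$\mathcal D(s)=g+\beta s-c^2\sqrt s\coth\sqrt s$$
is strictly convex on $[0,\infty)$, because $\sqrt s\coth\sqrt s=1+\sum_{n\ge1}2s/(s+n^2\pi^2)$. For $p>0$, $\mathcal D(p^2)$ has the sign of $\omega(p)-cp$.

At the reference values, $\mathcal D(k^2)=0$. If $c^2\ge g$, then $\mathcal D(0)\le0$, so $\mathcal D(k^2/4)<0$, as claimed in the theorem. In general, (3) and convexity give $\mathcal D>0$ on $(k^2,\infty)$. Hence, for all nearby parameters,
$$\omega(p)-cp\ge C^{-1}p^{3/2}\qquad(p\ge3k/2).\tag{19}$$
Since $\omega$ is increasing, there is a unique $k_1\in(k/2,k)$ with $\omega(k_1)=ck/2$. Define
$$\ell=\sqrt{k_1^2-k^2/4}>0,\qquad K_0=(k,0),\qquad K_\pm=(\pm k/2,\ell).$$
For $j\in\{0,+,-\}$, let $e_j=(1,\psi_j)e^{iK_j\cdot X}$, where
$$\psi_0=-\frac{ick}{G_k},\qquad\psi_\pm=\mp\frac{ick}{2G_{k_1}}.$$

**Step 2: the profile.** A line wave bounded in $\mathcal C^j$, $j\ge2$, is bounded in $\mathcal C^{j+1}$. Indeed, the second equation in (1) gains a derivative for $\eta$, and Neumann regularity for $G\psi=-c\eta_x$ then gains one for $\psi$. By interpolation, $r=|U_p|_{10}$ is small when $\delta$ is small.

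At frequency $K=(p,l)$, the operator $\mathcal L_0=D\mathcal F(0)$ has symbol
$$\begin{pmatrix}icp&G_{|K|}\\-g-\beta|K|^2&icp\end{pmatrix},\qquad\text{with eigenvalues }i\big(cp\pm\omega(|K|)\big).$$
Projecting off the mean in $\mathcal F(U_p)=0$ gives $\mathcal L_0U_p=O(r^2)$ in $\mathcal C^9\times\mathcal C^8$. By (19) and ellipticity, $\mathcal L_0$ has a bounded inverse from this space to $\mathcal C^{10}$ on the harmonics $jk$ with $|j|\ge2$. On the first harmonic, the first row gives $\hat\psi(k)=\psi_0\hat\eta(k)+O(r^2)$.

Translate so that $a=\hat\eta(k)\ge0$. Then $U_p=a(e_0+\bar e_0)+O(r^2)$. Hence $a\simeq r>0$ and
$$U_p=a(e_0+\bar e_0)+O(a^2)\quad\text{in }\mathcal C^{10}.$$

**Step 3: reduction to a matrix.** Take $\xi=K_+$, so that the available frequencies are $(k/2+jk,\ell)$, $j\in\mathbb Z$. By (19), zero is a semisimple double eigenvalue of $\mathcal L_0$ on this Bloch space, with eigenvectors $e_\pm$. On a fixed small circle around zero, the resolvent is uniformly bounded from $Y^0$ to $Y^{3/2}$. By (5) and (E2),
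$$D\mathcal F(U_p)=\mathcal L_0+aZ+O(a^2)\quad\text{in }\mathcal B(Y^{3/2},Y^0),\qquad Z=D^2\mathcal F(0)[e_0+\bar e_0,\,\cdot\,].$$
By perturbation theory for a semisimple eigenvalue, the eigenvalues inside the circle are those of a $2\times2$ matrix $a\Pi Z\Pi+O(a^2)$. Here $\Pi$ is the spectral projection onto $\operatorname{span}(e_+,e_-)$.

The operator $Z$ shifts frequencies by $\pm K_0$. It commutes with $u(x,y)\mapsto\overline{u(x,-y)}$, which exchanges $e_+$ and $e_-$. Therefore
$$\Pi Z\Pi=\begin{pmatrix}0&\mathfrak m\\\bar{\mathfrak m}&0\end{pmatrix}$$
for some $\mathfrak m\in\mathbb C$. If $\mathfrak m\neq0$ at the reference values, there is an eigenvalue $\lambda=a|\mathfrak m|+O(a^2)$, and the theorem follows.

**Step 4: the coupling does not vanish.** With $G(0)=|D|\tanh|D|$, the quadratic part of $\mathcal F$ is
$$\Big(-G(0)\big(\eta\,G(0)\psi\big)-\nabla\cdot(\eta\nabla\psi),\ \ \tfrac12(G(0)\psi)^2-\tfrac12|\nabla\psi|^2\Big).$$
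Since $K_+\cdot K_-=k_1^2-k^2/2$ and $K_0\cdot K_\pm=\pm k^2/2$, we get $D^2\mathcal F(0)[e_0,e_-]=(q_1,q_2)e^{iK_+\cdot X}$, where
$$q_1=\big(k_1^2-\tfrac{k^2}2-G_{k_1}^2\big)\psi_-+\big(\tfrac{k^2}2-G_kG_{k_1}\big)\psi_0,\qquad q_2=\big(G_kG_{k_1}-\tfrac{k^2}2\big)\psi_0\psi_-.$$
The eigenvectors of the symbol at $K_+$ are $(1,\pm\psi_+)$. Hence
$$\mathfrak m=\frac12\Big(q_1+\frac{q_2}{\psi_+}\Big)=-\frac{ick}4\,\Gamma,\qquad\Gamma=\frac{2k^2}{G_k}-3G_{k_1}+\frac{k^2/2-k_1^2}{G_{k_1}}.$$

Put $s=k_1/k<1$ and $\tau=G_{k_1}/G_k$. Since $\tanh$ is increasing and concave, $s^2\le\tau\le s$. At the reference values,
$$\frac14=\frac{\omega(k_1)^2}{\omega(k)^2}=\frac{g+\beta k_1^2}{g+\beta k^2}\,\tau\ge s^2\tau.$$
It follows that $s^2\le1/2$ and $\tau^3\le1/4<(2/3)^3$. Consequently
$$\frac{G_k}{k^2}\,\Gamma=2-3\tau\tanh^2k+\frac{1/2-s^2}{\tau}\ \ge\ 2-3\cdot4^{-1/3}>0.\qquad∎$$

**Proof of Corollary 3.** For $0<\beta/g<1/3$ and $c^2=g$, we have $\mathcal D(0)=0$ and $\mathcal D'(0)<0$. So $\mathcal D$ has a unique positive zero $k_0^2$, and (3) holds at $k=k_0$.

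We use only the following properties of the waves of [IK, Lo]. They are symmetric and converge exponentially, as $x\to\pm\infty$, to translates of a nonflat periodic wave. In the small-amplitude limit, that periodic wave tends to the uniform flow of Froude number 1, and its wavenumber tends to $k_0$.

Choose the vertical origin and the unit of length so that the tail has mean level 0 and mean depth 1. Choose $c$ so that its potential $\psi_p$ is periodic, and fix the additive constant so that $\psi_p$ has mean zero. The resulting changes in the parameters tend to zero with the amplitude. Symmetry and exponential convergence make $\psi_*$ bounded. Theorem 2 applies to the tail, and Theorem 1 then applies to the wave. ∎

**Proof of Corollary 4.** Jiao, Rodrigues, Sun and Yang [JRSY] prove that, for each finite depth and wavenumber, all Stokes waves of sufficiently small amplitude have an unstable Bloch eigenvalue for the three-dimensional linearized problem. The eigenfunction is smooth by the ellipticity noted in Lemma 6, so (2) holds. The Taylor and non-stagnation conditions hold by smallness. Apply Theorem 1 with $U_*=U_p$. ∎

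## 7. The fifth-order KP equation

Let $u_*$ be a generalized solitary wave as in [HW, Theorem 3], with periodic tail $\varphi$. Put $L=\partial_x^4+\partial_x^2-c+\varphi$. By [HW, Theorem 1], integrated once in $x$, there are $\sigma,\ell>0$ and a real nonconstant periodic function $q_0$ with
$$\sigma q_0'=(Lq_0')'-\ell^2q_0.$$
On $\Omega=\mathbb R\times(\mathbb R/2\pi\ell^{-1}\mathbb Z)$, a perturbation $w$ of $u_*$ satisfies
$$\partial_tw=\partial_x\big(\partial_x^4w+\partial_x^2w-cw+u_*w+\tfrac12w^2\big)+\partial_x^{-1}\partial_y^2w.\tag{20}$$
Solutions are understood through Duhamel's formula for the unitary group generated by the constant-coefficient part.

**Theorem 10.** *For small $\varepsilon$, there are solutions $w\in C([0,T_\varepsilon];H^3(\Omega))$ of (20), with $T_\varepsilon=O(\log(1/\varepsilon))$ and $w(0)\in C_c^\infty(\Omega)$, such that*
$$\|w(0)\|_{H^s}\le C_s\varepsilon^{3/2}\ \text{ for all }s,\qquad\|w(T_\varepsilon)-\langle w(T_\varepsilon)\rangle_y\|_{L^2}\ge C^{-1}\varepsilon^{-1/4}.$$
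*Here $\langle\cdot\rangle_y$ denotes the mean in $y$.*

*Proof.* Use packets (17) with envelopes $\alpha(\varepsilon x)$ and $\xi'=(0,j\ell)$, $j\in\mathbb Z$. Seek $w^a=w_0+\partial_xh$, where $w_0$ contains the terms with $j=0$ and $h$ those with $j\ne0$. Start from $h=\chi(\varepsilon x)e^{\sigma t}q_0(x)\cos\ell y$. The residual about $\varphi$ is the local expression
$$\partial_tw^a-\partial_x\big(Lw^a+\tfrac12(w^a)^2\big)-\partial_y^2h.$$

The operators to invert on the cell are $\nu-\partial_xL$ for $j=0$, and $\nu\partial_x-\partial_xL\partial_x+j^2\ell^2$ for $j\ne0$. Both are elliptic of index zero. Both are injective for real $\nu>\frac12\|\varphi'\|_{L^\infty}$: pair the equation for a kernel element $q$ with $q$, respectively $q'$, and take real parts. Their inverses are therefore meromorphic in $\nu$.

The residue formula of Lemma 6 and the induction of Proposition 9 now give, for any $M$, a residual that is $O(\rho^M)$ with all derivatives and is supported in $|x|\le1/\varepsilon$. Its $H^3$ norm is $O(\varepsilon^{-1/2}\rho^M)$. Translating $w^a$ far enough into the tail gives the same bound for the residual in (20).

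Work on the interval where $\varepsilon\le\rho\le\varepsilon^{1/8}$. There $|w^a|_4\le1$ for small $\varepsilon$. The constant-coefficient part of (20) is skew-adjoint and commutes with derivatives and mollifiers. The standard energy method therefore gives a unique solution $w=w^a+e$ with $e(t_\varepsilon)=0$, which continues as long as $\|e\|_{H^3}$ is bounded. While $\|e\|_{H^3}\le1$,
$$\frac d{dt}\|e\|_{H^3}\le C_0\|e\|_{H^3}+C_M\varepsilon^{-1/2}\rho^M,$$
with $C_0$ independent of $M$.

Choose $M\ge5$ with $M\sigma/2>C_0$. Then $\|e\|_{H^3}\le C\varepsilon^{-1/2}\rho^M=o(1)$ on the whole interval. At the initial time, $\|w\|_{H^s}=O(\varepsilon^{-1/2}\varepsilon^2)$. At the final time, the leading packet has zero mean in $y$ and $L^2$ norm comparable to $\varepsilon^{-1/2}\rho^2=\varepsilon^{-1/4}$. The other packets are $O(\varepsilon^{-1/2}\rho^{5/2})$ in $L^2$, which is of lower order. ∎
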